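\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Kos}{\mathsf K}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{center}
\Large\bf On Fr\"oberg's conjecture and the Borel-fixed ideals
of generic forms of large degree.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{4in}
\centerline{\bf Abstract}
\small
By Galligo's theorem an ideal of generic forms degenerates to a
Borel-fixed ideal with the same Hilbert function. Fr\"oberg conjectured
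a formula for this function in 1985. We prove that in characteristic
zero, in any given number of variables, his conjecture has at most
finitely many irredundant exceptions. In particular it holds for any
number of forms whose degrees exceed a bound depending only on the
number of variables. No relation among the degrees is assumed.
\end{minipage}
\end{center}

\section{Introduction}

The aim of this paper is to prove Fr\"oberg's conjecture for forms of
large degree. Galligo's theorem \cite{Ga} attaches a Borel-fixed ideal
to every homogeneous ideal, and Sherman \cite{Sh} showed that the
direction of approach on the Hilbert scheme is Borel-fixed as well.
Neither result says which Borel-fixed ideal is reached. For the ideal of
generic forms of degrees $d_1,\ldots,d_r$ in $n$ variables even its
Hilbert series is unknown. Fr\"oberg \cite{Fr} conjectured that the
series of the quotient is
\begin{equation}\label{froberg}
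 \left[\frac{\prod_{i=1}^r(1-T^{d_i})}{(1-T)^n}\right],
\end{equation}
where the brackets discard all terms from the first nonpositive
coefficient on. Moreno-Soc\'ias \cite{MS} conjectured a description of
the reverse lexicographic initial ideal itself, and Pardue \cite{Pa}
showed that this implies (\ref{froberg}); see also \cite{KY}.

The conjecture is known for $n=2$ \cite{Fr}, for $n=3$ \cite{An}, and
for $r\le n+1$ \cite{St}. For forms of one degree $d$ it is known in
degree $d+1$ \cite{HL}, and by recent work of Boij, Dannetun and
Lundqvist \cite{BDL} in degree $d+2$ when $d>2$, and below degree $2d$
when $n$ is large compared to $d$. Further ranges are treated in
\cite{Au,MM,Ne,BC}.

We show that in characteristic zero \emph{there is an integer $j_0(n)$
such that (\ref{froberg}) is correct, for every $r$, as soon as at most
$n+1$ of the $d_i$ are less than $j_0(n)$}. For each $n$ only finitely
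many irredundant sequences of degrees are left undecided. For large
degrees we also obtain the graded Betti numbers of Galligo's ideal in
the reverse lexicographic order.

The plan is the following. Section \ref{expected} fixes notation, and
section \ref{multiplication} studies multiplication by a generic form on
an arbitrary module. In section \ref{leading} we let the forms vary
along a projective line, and find the Hilbert function to leading order.
Sections \ref{primes} and \ref{cyclic} show that cyclic submodules
cannot be small, which removes the error term away from the degree where
the quotient dies. Section \ref{critical} narrows the remaining range of
degrees. In section \ref{main} we close it by imposing base points, and
prove the main theorem.

\section{The expected Hilbert function}\label{expected}

Generic Hilbert functions depend only on the characteristic. So we take
$K$ to be an algebraic closure of the field of rational functions over
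$\mathbf Q$ in countably many indeterminates, and set
$S=K[x_1,\ldots,x_n]$. A form is \emph{generic} if its coefficients are
indeterminates not used before. The partial derivatives extend to
commuting derivations of $K$.

Given positive reals $\delta_1\le\cdots\le\delta_r$, write
$\delta_U=\sum_{i\in U}\delta_i$, and for $m\ge1$ put
\[
 \chi_m(x)=\sum_{\delta_U\le x}(-1)^{|U|}
 \frac{(x-\delta_U)^{m-1}}{(m-1)!},\qquad
 z_m=\inf\{x>0\mid\chi_m(x)\le0\}.
\]
Set $z_0=0$. Let $F_m$ equal $\chi_m$ on $[0,z_m)$ and zero elsewhere.
The derivative of $\chi_m$ is $\chi_{m-1}$. \emph{A prime will always
indicate the omission of one specified form}, or of its number $\delta$.
Thus $\chi_m(x)=\chi'_m(x)-\chi'_m(x-\delta)$.

\begin{lemma}\label{numerical}
\begin{itemize}
\item[(i)] $F_m$ increases strictly on $(0,z_{m-1})$ and is
nonincreasing afterwards. If $z_{m-1}$ is finite then $z_{m-1}<z_m$.
\item[(ii)] $F_m(x)=\max\{F'_m(x)-F'_m(x-\delta),0\}$. Moreover
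$z_m\le z'_m$, and $x<z_m$ implies $x-\delta<z'_{m-1}$.
\item[(iii)] If $r<m$ then $z_m=\infty$ and $F_m$ is nondecreasing.
If $r\ge m$ then $z_m\le\delta_1+\cdots+\delta_m$.
\item[(iv)] If $r\ge m$ then $F_m$ decreases strictly on
$(\max\{z_{m-1},\delta_r\},z_m)$.
\end{itemize}
\end{lemma}

\begin{proof}
The cases $m=1$ and $r=0$ are clear, and we use induction on $r$. By (i)
for $F'_m$, once $F'_m(x)-F'_m(x-\delta)$ is nonpositive at some $x>0$
it stays so. This gives (ii). For (i), let $z_{m-1}<x<z_m$ and consider
\[
 \chi_{m-1}(x)=\chi'_{m-1}(x)-\chi'_{m-1}(x-\delta).
\]
If $x<z'_{m-1}$ this is nonpositive by (ii). Otherwise
$\chi'_{m-1}(x)\le0\le\chi'_{m-1}(x-\delta)$. Under the hypotheses of
(iv) the difference is negative: in the first case by (iv) and (i) for
$F'_{m-1}$, and in the second because $0<x-\delta<z'_{m-1}$. Finally,
for $r\le m$ the function $\chi_m$ is the convolution of the indicator
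functions of the intervals $[0,\delta_i)$ and of $m-r$ copies of
$[0,\infty)$. With (ii) this gives (iii).
\end{proof}

From now on our data depend on an integer $j$ running through an
infinite set. Limits are taken along a fixed nonprincipal ultrafilter,
and an assertion is meant to hold for a set of $j$ in the ultrafilter.
All degrees are $O(j)$, and $y\sim x$ means $y/j\to x$. An estimate
proved for all sequences of choices is automatically uniform, since one
may make the worst choice for each $j$. Until section \ref{main} the
number of forms is fixed.

A \emph{system of dimension $m\ge1$} consists of $q=n-m$ generic
\emph{small} forms, of degrees $o(j)$, and of \emph{large} forms
$f_1,\ldots,f_r$ of degrees $d_i\sim\delta_i>0$. We write $R$ for the
quotient of $S$ by the small forms, $D$ for the product of their
degrees, and
\[
 I=(f_1,\ldots,f_r)\subset R,\qquad A=R/I,\qquad \omega=Dj^{m-1}.
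\]
The Koszul complex of the $f_i$ on $R$ is $\Kos$. A space of dimension
$o(\omega)$ is \emph{negligible}.

The system is \emph{plain} if the $f_i$ are generic. It is
\emph{pointed} if $m\ge2$ and
\[
 f_i=\sum_{a=1}^{m-1}h_ag_{ia},\qquad
 \deg h_a=s:=\lfloor j^{1-1/(2n)}\rfloor,
\]
with $h_a$ and $g_{ia}$ generic. The ideal $I_Z=(h_1,\ldots,h_{m-1})$ of
$R$ then defines a set $Z$ of $Ds^{m-1}$ reduced points. For a plain
system we put $I_Z=R$ and $h_a=1$.

If $m\ge2$ then $R$ is a domain, and $R/(b)$ is negligible in each
degree for any nonzero $b$ of degree $o(j)$. So multiplication by $b$ on
$H_t(\Kos)$ has negligible kernel and cokernel, and replacing $f_i$ by
$bf_i$ changes $H_t(\Kos)$ negligibly. In particular a shift of degree
by $o(j)$ has a negligible effect on dimensions. We use this without
comment.

\section{Multiplication by a generic form}\label{multiplication}

Let $P$ be a polynomial ring graded by $\mathbf Z$ or $\mathbf Z^2$, the
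degree of each variable being a unit vector. Let $\one$ denote $1$ or
$(1,1)$. Take homomorphisms $\alpha,\beta:M\to N$ of graded $P$-modules,
and then a generic form $g\in P_t$, such that $f=\alpha+g\beta$ is
homogeneous. For a monomial $u\in P_t$ let $\partial_u$ be
differentiation by the coefficient of $u$ in $g$. It acts on $M$ and
$N$, which are defined over a field of constants. Let $\Phi_k\subset M$
be the $K$-span of the derivatives of order at most $k$ of elements of
$\ker f$. This is a graded submodule.

The case $k=0$ of the next lemma is a classical fact about linear spaces
of matrices. The chain $\Phi_k$ plays the part of the Wong sequence in
the theory of noncommutative rank \cite{FR,IKQS}.

\begin{lemma}\label{derivative}
We have $\beta P_{t+k\one}\Phi_k\subset f\Phi_{k+1}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
We use induction on $k$. Let $a\in\ker f$ and put
$[u_0;u_1,\ldots,u_k]=u_0\beta\partial_{u_1}\cdots\partial_{u_k}a$.
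Differentiating $fa=0$ gives
\[
 \sum_{i=0}^k[u_i;u_0,\ldots,\widehat{u_i},\ldots,u_k]
 =-f\partial_{u_0}\cdots\partial_{u_k}a\in f\Phi_{k+1}.
\]
If $X,Y$ are variables of the same degree, the operator
$\vartheta=X\partial_{Yv_1}-Y\partial_{Xv_1}$ commutes with $f$. Hence
\[
 [Xv_0;Yv_1,u_2,\ldots]-[Yv_0;Xv_1,u_2,\ldots]
 =v_0\beta\partial_{u_2}\cdots\partial_{u_k}\vartheta a
 \in v_0\beta\Phi_{k-1}.
\]
By induction $P_{k\one}$ multiplies this into $f\Phi_k$. A succession of
such exchanges interchanges $u_0$ with any $u_i$. So after
multiplication by an element of $P_{k\one}$ the $k+1$ summands above are
congruent modulo $f\Phi_k$. Now divide by $k+1$.
\end{proof}

\begin{corollary}\label{shrunk}
Let $c\to\infty$ with $c^2=o(j)$, and suppose the pieces of $M$ in
degrees $y+o(j)$ have dimension $O(\omega)$. Then for some $0\le k<c$
there is a subspace $V\subset M_{y+kc\one}$ containing
$P_{kc\one}(\ker f)_y$, such that $W=\beta P_{t+c\one}V$ lies in the
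image of $f$ and
\[
 \dim W+\dim(\ker f)_{y+(k+1)c\one}\le\dim V+o(\omega).
\]
\end{corollary}

\begin{proof}
Let $V_k=(\Phi_k)_{y+kc\one}$. For some $k<c$ we have
$\dim V_{k+1}\le\dim V_k+O(\omega/c)$. Take $V=V_k$, so that
$W\subset fV_{k+1}$.
\end{proof}

We will need one variant. Suppose that $f=g$, and that $M=N$ is a module
over a $\mathbf Z$-graded $P$-algebra $\tilde P$ with
$\tilde P_{i+1}=P_i\tilde P_1$ for all $i\ge0$. Then each $\Phi_k$ is a
$\tilde P$-module, and the corollary holds with $W=\tilde P_{t+c}V$.

\section{The Hilbert function to leading order}\label{leading}

The \emph{density} of a subspace $V\subset A_y$ is
$\lim(\dim V/\dim A_y)$. Part (ii) below is an asymptotic linear version
of the normalized matching property of a ranked poset.

\begin{theorem}\label{asymptotic}
Take a plain or pointed system of dimension $m\ge2$, possibly with
further generic large forms added. Let $y\sim x$.
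\begin{itemize}
\item[(i)] We have $\dim A_y/\omega\to F_m(x)$. If $x<z_m$ then
$H_t(\Kos)_y$ is negligible for $t\ge1$.
\item[(ii)] If $0<x<\tilde x<z_m$ and $\tilde y\sim\tilde x$, then for
every $V\subset A_y$ the density of $S_{\tilde y-y}V$ is at least that
of $V$.
\end{itemize}
\end{theorem}

We first treat plain systems with $q=0$, by induction on $n$ and then on
$r$. For $n=1$ both assertions are evident provided $x$ is not one of
the $\delta_U$, and this is all we will use. So let $m=n\ge2$.

\begin{proof}[Proof of (i) for $q=0$]
For $r=0$ there is nothing to prove. Otherwise apply corollary
\ref{shrunk} to the omitted form acting on $A'$. By (ii) for $A'$, its
kernel in degree $\sim x-\delta$ has dimension at most
\[
 \max\{F'_n(x-\delta)-F'_n(x),0\}\,\omega+o(\omega).
\]
This bound is trivial if either value of $F'_n$ is zero. Lemma
\ref{numerical}(ii) and the long exact sequence of Koszul homology now
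give (i).
\end{proof}

For (ii) we let forms in $n-1$ variables move along $\P^1$. Let $\bar S$
be a polynomial ring in $n-1$ variables. Given $e\in\mathbf N^r$, take
generic elements $\varphi_i\in\bar S_{d_i}\otimes H^0(\O_{\P^1}(e_i))$.
The degree $y$ part of their Koszul complex is a complex $\cK_y$ of
bundles on $\P^1$, with
\[
 \bigoplus_{|U|=t}\bar S_{y-d_U}\otimes\O(-e_U)
\]
in cohomological degree $-t$. Suppose $0<x<z_n$ and $\chi_{n-1}(x)\ne0$.
Set $\varepsilon=1$ if $\chi_{n-1}(x)>0$, and $\varepsilon=0$ otherwise.
Put
\[
 \Psi(p,e)=\dim\mathbb H^\varepsilon(\cK_y\otimes\O(p)),\qquad
 \sigma_i=-\frac{\chi'_{n-1}(x-\delta_i)}{\chi_{n-1}(x)},
\]
where the prime omits the $i$th form. From the definition of $\chi_n$
one finds
\begin{equation}\label{euler}
 L(x):=\sum_i\sigma_i\delta_i=x-(n-1)\frac{\chi_n(x)}{\chi_{n-1}(x)}.
\end{equation}

\begin{proposition}\label{line}
For all such $x$ outside a finite set, and for $0<\tau\le1$, we have
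$\Psi(p,e)=o(j^{n-1})$ whenever $e_i\sim\tau\delta_i$ and
$p\sim\tau L(x)$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial since then $L=0$.
Exclude the numbers $\delta_U$, the numbers $z'_{n-1}$, the exceptional
sets for $r-1$ forms, and the translates of the latter by the
$\delta_i$. Write $1_i$ for the $i$th unit vector. Twists are rounded to
integers. We have
\begin{gather}
 \Psi(p\pm1,e),\ \Psi(p,e+1_i)\le\Psi(p,e)+O(j^{n-2}),\label{lip}\\
 \Psi(p+\tilde p,e+\tilde e)\le\Psi(p,e)+\Psi(\tilde p-1,\tilde e).
 \label{subadd}
\end{gather}
For the bound on $\Psi(p,e+1_i)$, multiply $\varphi_i$ by a linear form
on $\P^1$ and use semicontinuity. For (\ref{subadd}), degenerate $\P^1$
to two lines meeting in a point, carrying generic sections which agree
at that point. These sections extend to the smoothing since their
degrees are nonnegative.

Fix a large integer $N$ and put $a_i=\lfloor d_i/N\rfloor$. Start at
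$e=(a_i)$ and $p=\sum\sigma_ia_i$, where trivially $\Psi=O(j^{n-1}/N)$.
A \emph{round} consists in adding $a_i$ to $e_i$ and $\sigma_ia_i$ to
$p$, for $i=1,\ldots,r$ in turn. We show that in the $k$th round,
$k\le N$, each of these steps raises $\Psi$ by at most
$O(j^{n-1}/kN)$. The constants do not depend on $k$ or $N$. The total is
then $O(j^{n-1}\log N/N)$, and the proposition follows from (\ref{lip})
as $N\to\infty$.

Fix $i$, drop it from $a_i,d_i,\delta_i,\sigma_i$, and put
$u=\chi'_{n-1}(x)$ and $v=\chi'_{n-1}(x-\delta)$. Thus
$\sigma=v/(v-u)$. By lemma \ref{numerical}(ii) we have $v>0$ if
$x>\delta$, while $v=0$ if $x<\delta$.

\emph{Case 1: $x<z'_{n-1}$.} By (\ref{subadd}) it suffices to show that
$\Psi(\sigma a,a1_i)=o(j^{n-1})$. This is trivial if $v=0$. Otherwise
$\sigma>1$ when $\varepsilon=0$, and $\sigma<0$ when $\varepsilon=1$.
The other forms are now constant along $\P^1$. Let $\bar A'$ be their
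quotient. Their higher Koszul homology has dimension $o(j^{n-2})$, so we
must bound the cokernel of
\[
 \varphi_i:\bar A'_{y-d}\otimes H^\varepsilon(\O(\sigma a-a))
 \longrightarrow\bar A'_y\otimes H^\varepsilon(\O(\sigma a)).
\]
The two sides have the same dimension to leading order. Apply corollary
\ref{shrunk} to the bigraded module
$\bar A'\otimes\bigoplus_pH^\varepsilon(\O(p))$. In a given bidegree the
subspaces $V$ maximizing $\dim V-\dim W$ are closed under sums. The
largest is therefore $\mathrm{SL}_2$-invariant, and so has the form
$V_0\otimes H^\varepsilon(\O(p))$. For such $V$, part (ii) of the
theorem in $n-1$ variables gives $\dim V-\dim W\le o(j^{n-1})$. So the
kernel of $\varphi_i$ is negligible in a bidegree within $o(j)$ of ours.
The same then holds in our bidegree, since the variables act there with
kernels and cokernels of dimension $O(j^{n-2})$.

\emph{Case 2: $x>z'_{n-1}$.} Now $u\le0$, $\varepsilon=0$ and
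$0\le\sigma\le1$. Write $\cH_t$ for the homology sheaves of $\cK_y$. By
(i) in $n-1$ variables, $\cH_0$ and $\cH_0(\cK'_y)$ have rank
$o(j^{n-2})$. There are exact sequences
\begin{gather*}
 0\to H^1(\cH_1(p))\to\mathbb H^0(\cK_y(p))\to H^0(\cH_0(p))\to0,\\
 \cX\to\cH_1\to\cY\to0,
\end{gather*}
where $\cX=\cH_1(\cK'_y)$, and $\cY$ is the kernel of
$\cH_0(\cK'_{y-d})(-e_i)\to\cH_0(\cK'_y)$.

Let $\cG(p)$ be the quotient of $\cH_1(p)$ by the subsheaf generated by
its sections. It is a sum of, say, $\gamma$ line bundles of negative
degree. Let $\cG_X$ be the image of $\cX$ in $\cG$, let
$\cG_Y=\cG/\cG_X$, and let $\gamma_X,\gamma_Y$ be their ranks. The first
sequence gives
\begin{equation}\label{gamma}
 \gamma\le\Psi(p-1,e)-\Psi(p,e)+o(j^{n-2}).
\end{equation}
Multiply $\varphi_i$ by the equation of a general point of $\P^1$. The
new complex is a subcomplex of $\cK_y$, and the quotient is the fibre of
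$\cK'_{y-d}[1]$ at that point. So $\mathbb H^0$ grows by the codimension
of the image of $H^0(\cH_1(p))$ in the fibre of $\cH_0(\cK'_{y-d})$.
By semicontinuity,
\begin{equation}\label{gammaY}
 \Psi(p,e+1_i)\le\Psi(p,e)+\gamma_Y+o(j^{n-2}).
\end{equation}

Put $\tau=k/N$. Suppose that $ka_l\le e_l\le(k+1)a_l$ for all $l$, and
that $p=\tau L(x)j+O(j/N)$. We claim
\begin{equation}\label{share}
 \gamma_Y\le\sigma\gamma+O(j^{n-2}/k).
\end{equation}
If $u=0$ then $\sigma=1$, and if $v=0$ then $\cY=0$, so assume $u<0<v$.
Put $L_X=L'(x)$ and $L_Y=\delta+L'(x-\delta)$. By (\ref{euler}),
\[
 L_X>x>L_Y,\qquad L(x)=(1-\sigma)L_X+\sigma L_Y.
\]
Let $p_X=\tau L_Xj$ and $p_Y=\tau L_Yj$. By induction and (\ref{lip}),
the numbers
\[
 h^1(\cX(p_X)),\qquad h^0(\cH_0(\cK'_y)(p_X)),\qquad
 h^1(\cH_0(\cK'_{y-d})(p_Y-e_i))
\]
are $O(j^{n-1}/N)$. Since $p_Y<p_X$, so is $h^1(\cY(p_Y))$. These bounds
on $h^1$ pass to the quotients $\cG_X$ of $\cX$ and $\cG_Y$ of $\cY$.
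The Euler characteristic of $\cG(p)$ is nonpositive, so Riemann--Roch
gives
\[
 \gamma_X(p-p_X)+\gamma_Y(p-p_Y)\le O(j^{n-1}/N).
\]
As $p_X-p=\sigma(p_X-p_Y)+O(j/N)$, this is (\ref{share}).

Combining (\ref{gamma}), (\ref{gammaY}) and (\ref{share}) we find
\[
 \Psi(p,e+1_i)\le(1-\sigma)\Psi(p,e)+\sigma\Psi(p-1,e)+O(j^{n-2}/k).
\]
Iterate this $a$ times. Up to $O(j^{n-1}/kN)$, it bounds
$\Psi(p+\sigma a,e+a1_i)$ by the mean of $\Psi(p+\sigma a-B,e)$, where
$B$ has the binomial distribution with parameters $a,\sigma$. The mean
of $|B-\sigma a|$ is $O(\sqrt j)$, so (\ref{lip}) finishes the proof.
\end{proof}

\begin{proof}[Proof of (ii) for $q=0$]
Regard $\P^{n-1}$ as the space of binary forms of degree $n-1$. Pairs
consisting of a root and a form make up a hypersurface of bidegree
$(n-1,1)$ in $\P^1\times\P^{n-1}$. It is isomorphic to
$\P^1\times\P^{n-2}$, and is finite over $\P^{n-1}$. This makes $S$ a
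Noether normalization of the Segre ring
$\tilde S=\bigoplus_kH^0(\O(k))\otimes\bar S_k$, which is a free
$S$-module generated in degrees $0$ and $1$.

Take $x$ as in proposition \ref{line}, let $p\sim L(x)$ and $\mu=p-y$,
and consider the $\tilde S$-module
\[
 Q=\bigoplus_{k\ge0}H^\varepsilon(\O(\mu+k))\otimes\bar S_k.
\]
This is Schwarzenberger's construction. By (\ref{euler}), $\mu$ is
positive if $\varepsilon=0$ and negative if $\varepsilon=1$. The
equation of the hypersurface gives a presentation
\begin{equation}\label{presentation}
 S(-1)^{|\mu-n+2|}\to S^{|\mu+1|}\to Q\to0.
\end{equation}
For $e=(d_i)$ the $\varphi_i$ are generic elements of $\tilde S_{d_i}$,
and the proposition says that $(Q/\sum\varphi_iQ)_y$ is negligible.

Replace the $\varphi_i$ by the $f_i$, one at a time. Let $M$ be the
quotient of $Q$ by the other $r-1$ forms. The variant of corollary
\ref{shrunk}, applied to $f_i$, gives $V$ and $W$ with
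$x_1^c\varphi_iV\subset W$. In the degrees concerned $x_1$ acts on $Q$,
and hence on $M$, with kernel and cokernel of dimension $O(j^{n-2})$. So
the kernel of $f_i$ on $M_{y-d_i}$ exceeds that of $\varphi_i$ by at
most $o(\omega)$ in dimension. The same is then true of the cokernels.
We conclude that $(Q\otimes_SA)_y$ is negligible.

Let $G$ be any quotient of $A$, with Hilbert function $g$. Tensoring
(\ref{presentation}) with $G$ and using (\ref{euler}) we obtain
\[
 g(y)\le\left(1+\frac{\chi_{n-1}(x)}{j\chi_n(x)}\right)g(y-1)+o(j^{n-2}).
\]
This also holds inside an interval where $\chi_{n-1}=0$, because there
$\dim(A/x_nA)_y=o(j^{n-2})$. Near the finitely many remaining points we
use $g(y)\le g(y-1)+O(j^{n-2})$. Summing over $y$ shows that the limit
of $g(y)/\dim A_y$ does not increase with $x$. Now take $G=A/SV$.
\end{proof}

\begin{proof}[Proof of theorem \ref{asymptotic} in general]
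Specialize the small forms to powers of $x_1,\ldots,x_q$. Specialize the
large forms to generic forms of $K[x_{q+1},\ldots,x_n]$, multiplied by
$x_n^s$ for those required to lie in $I_Z$. The factor $x_n^s$ has a
negligible effect. Without it the Koszul complex is a sum of $D$ copies
of the complex already treated, shifted by $o(j)$. Semicontinuity and
the Euler characteristic give (i).

Assertion (ii) holds for the special algebra, as one sees by filtering a
subspace by the $D$ summands. A violation for the general algebra is a
pair of subspaces of $S_y$ and $S_{\tilde y}$, of given dimensions,
which contain the corresponding pieces of the ideal and are such that
the first multiplies into the second. Since Grassmannians are proper,
such a pair would specialize.
\end{proof}

Before the maximum of the Hilbert function, density increases strictly.

\begin{proposition}\label{strict}
In theorem \ref{asymptotic}(ii), suppose that $x<z_{m-1}$ and that $V$
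has density $\rho$ with $0<\rho<1$. Then $S_{\tilde y-y}V$ has density
greater than $\rho$.
\end{proposition}

\begin{proof}
Otherwise a submodule $T\subset A$ has constant density $\rho$ on an
interval $(x_0,x_1)$ with $0<x_0<x_1<z_{m-1}$. We slide this interval to
the left. Let $0<\eta<\min\{x_0,x_1-x_0\}$ and take a generic form $b$
of degree $\sim\eta$. Let $\rho_1$ be the density of $(T:b)$ in $A$, and
$\rho_2$ that of the image of $T$ in $A/bA$. For $x_0<w<x_1$ the kernel
of $b$ on $A$ is negligible in degree $\sim w-\eta$, so
\[
 \rho F_m(w)=\rho_1(w-\eta)F_m(w-\eta)
 +\rho_2(w)\bigl(F_m(w)-F_m(w-\eta)\bigr).
\]
Both weights on the right are positive.

Let $w>x_0+\eta$. As $T$ has constant density and $F_m$ increases,
theorem \ref{asymptotic}(ii) shows that no subspace of $A/T$ shrinks by
more than $o(\omega)$ between $w-\eta$ and $w$. By corollary
\ref{shrunk}, $b$ has negligible kernel on $A/T$ in some degree
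$\sim w-\eta$. There $\rho_1=\rho$, and hence $\rho_2=\rho$ in the
corresponding degree $\sim w$. By theorem \ref{asymptotic}(ii) for $A$
and for $A/bA$, both densities are at most $\rho$ for smaller $w$. The
displayed identity forces equality. So $(T:b)$ has density $\rho$ on
$(x_0-\eta,x_1-\eta)$.

In finitely many steps we make $x_0$ as small as we like, keeping $\rho$
and the length of the interval. In low degrees $A$ is the domain $R$. An
element of degree $\sim2x_0$ therefore generates a subspace of density
$(1-2x_0/w)^{m-1}$ at a fixed small $w$. This exceeds $\rho$ when $x_0$
is small, a contradiction.
\end{proof}

\section{Primes cut out in low degree}\label{primes}

For a homogeneous prime $\pp$ let $H_\pp$ be the Hilbert function of
$S/\pp$. The next proof uses the jumps of multiplier ideals \cite{ELSV}
and the usual perturbation to break ties.

\begin{lemma}\label{lowprimes}
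Let $0\ne\fa\subsetneq S$ be generated by forms of degree at most $e$,
and put $e_1=ne+1$.
\begin{itemize}
\item[(i)] If $\fa$ kills a homogeneous element $\xi\ne0$ of a graded
module, there is a form $u$ of degree at most $e_1$ such that $u\xi$ is
nonzero and is killed by a minimal prime of $\fa$.
\end{itemize}
Let $\pp$ be a minimal prime of $\fa$, and let $P$ be a linear Noether
normalization of $S/\pp$.
\begin{itemize}
\item[(ii)] Forms of $\pp$ of degree at most $e_1$ generate $\pp S_\pp$.
\item[(iii)] $S/\pp$ contains a free module $\bigoplus P(-a_i)$ of full
rank with $0\le a_i\le e_1$, and it embeds in $\bigoplus P(a_i)$.
\item[(iv)] $\pp$ is defined over a field of transcendence degree at
most $nH_\pp(e_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pp_1,\pp_2,\ldots$ be the minimal primes. For small positive
rationals $c_a$ and $0\le\lambda\le1$ consider the multiplier ideals
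\[
 J(\lambda)=\mathcal J\bigl(\fa^{n\lambda}
 \textstyle\prod_a\pp_a^{c_a\lambda}\bigr)\subset S
\]
on affine $n$-space. We use two facts from \cite[Chapter 9]{La}.
Skoda's theorem gives $\mathcal J(\fa^n)\subset\fa$, so
$J(1)\subset\fa$. By Nadel's theorem, the multiplier ideal on $\P^n$ of
a product of ideals generated in degrees $b_i$, with exponents
$\lambda_i$, has no higher cohomology in twists greater than
$\sum\lambda_ib_i-n-1$. Apply this to the projective cones over our
ideals. For small $c_a$ it shows that every $J(\lambda)$ has regularity
at most $e_1$.

On a common log resolution, $J(\lambda)$ jumps when a divisor $E$ makes
\[
 \lambda\bigl(n\operatorname{ord}_E\fa
 +\textstyle\sum_ac_a\operatorname{ord}_E\pp_a\bigr)
\]
a positive integer. The required order of vanishing along $E$ then rises
by one. Choose the $c_a$ off finitely many hyperplanes, so that two
divisors jump together only if the expressions in parentheses are
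proportional as functions of the $c_a$. All divisors jumping together
then have positive order on one and the same $\pp_a$. We obtain a chain
$S=J_0\supset J_1\supset\cdots\supset J_l$ of ideals of regularity at
most $e_1$, with $J_l\subset\fa$, in which each $J_{i-1}/J_i$ is killed
by a minimal prime.

For (i), take the last $J_i$ not killing $\xi$ and a suitable generator
$u$ of it. Next take the first $J_i$ contained in $\pp$. The minimal
prime killing $J_{i-1}/J_i$ must be $\pp$, so $J_iS_\pp=\pp S_\pp$. This
is (ii). The module $J_{i-1}/J_i$ has regularity at most $e_1$, so it is
generated over $P$ in degrees at most $e_1$. It maps generically onto
$S/\pp$. This gives the free submodule in (iii), and the trace form
embeds $S/\pp$ in its dual.

For (iv) we may assume $\dim S/\pp>0$. A derivation of $K$, applied to
coefficients, induces an $S$-linear map $\pp\to S/\pp$. By (ii) this map
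is determined by its values on at most $n$ forms of degree $e_1$. If it
is zero then the derivation preserves $\pp$, and so kills the
coefficients of its reduced Gr\"obner basis. The bound follows.
\end{proof}

Suppose $\dim S/\pp\ge2$ and $e=o(j)$. Then (iii) gives the following
estimates in degrees $O(j)$. The quotient of $S/\pp$ by the free
submodule has dimension $O(e/j)H_\pp(j)$. Its quotient by a form
$b\notin\pp$ has dimension $O((e+\deg b)/j)H_\pp(j)$. If $k\le j$ and
$k/e\to\infty$, then $H_\pp(e_1)=o(H_\pp(k))$ and
$H_\pp(j)=O((j/k)^n)H_\pp(k)$.

\section{Cyclic submodules}\label{cyclic}

We prove the next two propositions together, by induction on $n$. Graded
duals, written with a star, are $S$-modules in the usual way.

\begin{proposition}\label{vanishing}
Take a plain or pointed system of dimension $m$, and let $y\sim x$.
\begin{itemize}
\item[(i)] If $x<z_m$ then $H_t(\Kos)_y=0$ for $t\ge1$.
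\item[(ii)] If $x>z_m$ and the system is plain then $A_y=0$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{large}
Take a plain or pointed system of dimension $m\ge2$, and let $y\sim x$.
Let $\xi\ne0$ belong to
\begin{itemize}
\item[(a)] $(I_Z/I)_y^*$, where $r\ge m$ and
$x>\max\{z_{m-1},\delta_r\}$; or
\item[(b)] $A_y$, where $x<z_{m-1}$.
\end{itemize}
Then for every $c>0$ the number $\|\xi\|=\max_{k\le cj}\dim S_k\xi$ is
not $o(\omega)$.
\end{proposition}

\begin{proof}[Proof of proposition \ref{large}]
We assume proposition \ref{vanishing} in fewer than $n$ variables. In
case (b) we also assume its part (i) for the given system. We may take
$3c<|x-z_{m-1}|$. Let $\eta$ denote any nonzero multiple of $\xi$ by a
form of degree $o(j)$.

\emph{Step 1. No regular sequence $\mathbf b$ of $m-1$ forms of degree
$o(j)$ in $R$ kills $\eta$.}

In case (b), exactness of $\Kos$ identifies $(0:_A\mathbf b)$ with
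$H_{m-1}(\Kos\otimes R/(\mathbf b))$ in the degrees concerned, up to a
shift $o(j)$. But $\Kos_{m-1}$ is zero in these degrees, by lemma
\ref{numerical}(iii).

In case (a), lift $\eta$ to a functional on $R$. It kills $I$ and
$\mathbf bI_Z$. The latter ideal contains a regular sequence of $m-1$
forms of degree $o(j)$. Beyond degree $o(j)$, each graded piece of the
quotient by this sequence is the space of functions on a finite scheme.
Since $r\ge m$, the $f_i$ generate the sheaf associated to $I_Z$. Since
$x>\delta_r$, the ideals $I$ and $I_Z$ therefore have the same image in
this quotient in the degree of $\eta$. So $\eta=0$, which is absurd.

\emph{Step 2. Let $\theta\to0$ with $\theta j\ge1$. Let $\pp$ be a
minimal prime of an ideal of $S$ which is generated in degrees at most
$\theta j$ and is nonzero in $R$. If $\pp\eta=0$ then}
\begin{equation}\label{small}
 \|\eta\|=O(\theta^{1/(2n)})H_\pp(j).
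\end{equation}

By step 1 we have $\dim S/\pp\ge2$, and some $h=h_a$ is not in $\pp$.
Put $\ell=\operatorname{codim}\pp$ and $k=\lceil\theta^{1/2}j\rceil$.
Suppose there are $q_0$ small forms of degree at most $k$. If one of
them is not in $\pp$ then (\ref{small}) is immediate, as it kills
$\eta$. So assume they all lie in $\pp$. They generate a prime strictly
smaller than $\pp$, whence $\ell>q_0$. Let $\mathbf f$ be the list of
the remaining forms, small and large. It will suffice to show
\begin{equation}\label{smallH}
 \dim H_t(\mathbf f;S/\pp)_{\tilde y}=O(\theta^{1/(2n)})H_\pp(j)
 \quad\mbox{for }|\tilde y-y|\le2cj,
\end{equation}
where $t=0$ in case (a), and $t\ge\ell-q_0$ in case (b).

In case (a) this suffices because multiplication by the $h_a$ embeds
$S\eta$ in a sum of at most $m-1$ copies of $(A/\pp A)^*$.

In case (b) take $\ell$ forms $\mathbf b$ of degree $O(\theta j)$
generating $\pp S_\pp$, and let $\mathsf E$ be their Koszul complex over
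$S$. Maps $S/\pp\to\mathsf E$ in the derived category correspond to
elements of $\operatorname{Ext}^\ell_S(S/\pp,S)$, since the lower Ext
modules vanish. Up to a shift $O(\theta j)$ this module is
$\operatorname{Hom}_P(S/\pp,P)$, with $P$ as in lemma \ref{lowprimes}.
The trace thus gives a composite $\mathsf E\to S/\pp\to\mathsf E$ of
degree $O(\theta j)$, which is an isomorphism at $\pp$. Represent it by
a chain map. Its top component is multiplication by a form $w$, and
$w\notin\pp$ because $\mathsf E_\pp$ is minimal. In our degrees $A$ may
be replaced by the Koszul complex over $S$ of all the forms. Hence
multiplication by $w$ on $H_\ell(\mathsf E\otimes A)=(0:_A\mathbf b)$
factors through their $\ell$th Koszul homology on $S/\pp$. As $q_0$ of
the forms vanish there, (\ref{smallH}) bounds $wS\eta$. Finally
$S\eta/wS\eta$ is a quotient of $S/(\pp,w)$.

We now prove (\ref{smallH}). The difficulty is that $\pp$ depends on
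$\mathbf f$. The reduction of $\mathbf f$ modulo $\pp$ is a point of a
vector space $\mathcal E$, namely a sum of graded pieces of $S/\pp$ and
of its ideal generated by the $h_a$. By lemma \ref{lowprimes}(iv), the
closure of this point over the field of definition of $\pp$ and the
$h_a$ has codimension $o(H_\pp(k))$ in $\mathcal E$. Consider the closed
cone in $\mathcal E$ on which the homology in (\ref{smallH}) is at least
as large as at $\mathbf f$. It therefore has a component of codimension
$o(H_\pp(k))$.

Choose generic forms $g_i\in P$ of the appropriate degrees. Intersect
the component with the linear space of lists $(g_iv_i)$, where
$v_i\in(S/\pp)_k$, with an extra factor $h$ for each large form. Both
pass through the origin, so the intersection has codimension less than
$H_\pp(k)$ in this space. It thus contains a list with every $v_i\ne0$.
Removing the factors $v_i$ and $h$, and replacing $S/\pp$ by its free
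submodule, changes the homology by $O((k+s)/j)H_\pp(j)$. This is
$O(\theta^{1/(2n)})H_\pp(j)$.

What remains is a sum of copies of $H_t(\mathbf g;P)$. The $g_i$ arise
from a plain system of dimension $m-1$ in $n-q_0-1$ variables, with the
same $\delta_i$, by setting $\ell-q_0-1$ variables equal to zero. Apply
proposition \ref{vanishing} to that system. In case (a) its quotient
vanishes in our degrees. In case (b) its Koszul complex is exact up to
our degrees, so $H_t(\mathbf g;P)$ vanishes there for $t>\ell-q_0-1$.
This proves (\ref{smallH}).

\emph{Step 3.} Suppose $\|\xi\|=o(\omega)$. Then
$\lambda=\|\eta\|/\omega\to0$ for every $\eta$. For $1\le k\le j$ the
dimension of $R_k$ is at least a constant times $(k/j)^{n-1}\omega$. So
$\eta$ is killed by a form which is nonzero in $R$ and has degree at
most $\theta_0j$, where $\theta_0=O(\lambda^{1/(n-1)})$. Put
$\theta_{i+1}=\theta_i^{1/(4n^2)}$ for $i<n$. Let $\fa_i$ be generated
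by the forms of degree at most $\theta_ij$ which kill $\eta$.

By lemma \ref{lowprimes}(i), a minimal prime $\pp_n$ of $\fa_n$ kills
some $u\eta\ne0$ with $\deg u\le n\theta_nj+1$. Choose minimal primes
$\pp_0\subset\cdots\subset\pp_n$ of $\fa_0,\ldots,\fa_n$. They are
nonzero, so $\pp_i=\pp_{i+1}=:\pp$ for some $i$. Since
$\pp\supset\fa_{i+1}$, we have
$H_\pp(\lfloor\theta_{i+1}j\rfloor)\le\|\eta\|$. Step 2, applied with
$\theta_i$, gives
\[
 \|u\eta\|=O\bigl(\theta_i^{1/(2n)}\theta_{i+1}^{-n}\bigr)\|\eta\|
 =O(\theta_i^{1/(4n)})\|\eta\|\le\tfrac12\|\eta\|.
\]
The degree of $u$ is $O(\lambda^\kappa j)$, with $\kappa>0$ depending
only on $n$. Start from $\xi$ and repeat. As $\lambda$ is halved each
time, the total degree used is $O((\|\xi\|/\omega)^\kappa j)=o(j)$. Our
estimates are uniform over multiples within such a bound, so for a fixed
large $j$ the process never stops. This is impossible, since
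$\|\eta\|\ge1$.
\end{proof}

\begin{proof}[Proof of proposition \ref{vanishing}]
For $m=1$ we have $z_1=\delta_1$, and both parts are statements about
complete intersections. Let $m\ge2$.

We prove (i) by induction on $r$. It is enough to show that $f_r$ is
injective on $A'_{y-d_r}$. Suppose it kills $\xi\ne0$. By lemma
\ref{numerical}(ii), proposition \ref{large}(b) applies to $\xi\in A'$.
With theorem \ref{asymptotic}(ii) it shows that $S\xi$ has positive
density at $x$. Apply corollary \ref{shrunk} to $f_r$, with $\beta=h_1$.
Then $W$ is not negligible, and $\dim W\le\dim V+o(\omega)$. So $V$ is
not negligible either, and theorem \ref{asymptotic}(ii) gives
$F'_m(x)\le F'_m(x-\delta_r)$. This contradicts $x<z_m$.

For (ii), discard the forms with $\delta_i\ge x$, which does not change
$z_m$. If $A_y\ne0$ then proposition \ref{large}(a) shows that $A$ is
not negligible in some degree beyond $z_m$. This contradicts theorem
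\ref{asymptotic}(i).
\end{proof}

\section{The critical degree}\label{critical}

For $t=0,1,2$ let $\Kos^{(t)}$ be the subcomplex of $\Kos$ whose $i$th
term is $I_Z^{t-i}\Kos_i$, where nonpositive powers of $I_Z$ mean $R$.
Then $H_1(\Kos^{(1)})=H_1(\Kos)$, while $H_1(\Kos^{(2)})$ is the
subspace of classes of syzygies whose coefficients vanish on $Z$. The
higher homology is that of $\Kos$.

\begin{proposition}\label{window}
Take a plain or pointed system with $r>m\ge2$ and $\delta_r<z_m$. Let
$y\sim z_m$, and let $w\to\infty$ with $w=o(j)$. Then $H_i(\Kos)_y=0$
for $i\ge2$, and for $t=1,2$,
\[
 H_1(\Kos^{(t)})_y\ne0\ \Longrightarrow\ H_0(\Kos^{(t)})_{y+w}=0.
\]
\end{proposition}

\begin{proof}
Write $z=z_m$ and $\delta=\delta_r$, and let primes omit $f_r$. We have
$F'_m(z)=F'_m(z-\delta)>0$. So $z<z'_m$, and $z-\delta<z'_{m-1}$ by
lemma \ref{numerical}(i) and (iv). By proposition \ref{vanishing} the
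complexes $\Kos'^{(t)}$ have no higher homology up to degrees $\sim z$.
This gives the first assertion.

Suppose the implication fails. Then
\[
 f_r:M=H_0(\Kos'^{(t-1)})\longrightarrow N=H_0(\Kos'^{(t)})
\]
kills some $\xi\ne0$ of degree $y-d_r$, and a functional $\phi\ne0$ on
$N_{y+w}$ vanishes on its image. Note that $M\subset A'$. Regard $\phi$
as a functional on $(I_Z^t)_{y+w}$ and extend it to $R_{y+w}$. If $t=1$
put $h=h_1$ and $\psi=\phi$. If $t=2$ choose $h=h_a$ with $\phi$ nonzero
on $hI_Z$, and put $\psi=h\phi$. In both cases $\psi$ kills $I$ but not
$I_Z$.

Apply corollary \ref{shrunk} with $\beta=h$ and $c^2\le w$, and let
$T\subset A'$ be generated by $V$. Since $W$ lies in the image of $f_r$,
the module $hT$ annihilates $\psi$. By proposition \ref{large}(a), $T$
has density less than $1$ in some degree beyond $z-\delta$. By
proposition \ref{large}(b), applied to $\xi$, it has positive density in
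some degree before $z$. On the other hand $\dim W\le\dim V+o(\omega)$
and $F'_m(z)=F'_m(z-\delta)$. So the density of $T$ is constant from
$z-\delta$ to $z$. This contradicts proposition \ref{strict}.
\end{proof}

\section{Fr\"oberg's conjecture in large degrees}\label{main}

We need one more lemma, which lets us bound the number of forms.

\begin{lemma}\label{covering}
There is a constant $C=C(n)$ with the following property. Let $R$ be the
quotient of $S$ by $q<n$ generic forms. If $0\le e_i\le t$ and
$\sum\dim R_{e_i}\ge C\dim R_t$, then $R_t=\sum u_iR_{e_i}$ for suitable
$u_i\in R_{t-e_i}$.
\end{lemma}

\begin{proof}
By semicontinuity we may take the forms to be powers of
$x_1,\ldots,x_q$. Round their degrees up to powers $D_1,\ldots,D_q$ of
two, and set $D_a=\infty$ for $q<a<n$. Represent a monomial of degree
$t$ by its first $n-1$ exponents. For $l$ a power of two, a
\emph{cell of level $l$} is a dyadic box with sides $\min\{l,D_a\}$. If
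$l$ is comparable to $e+1$ then its volume is comparable to $\dim R_e$.

Let $l_i$ be the largest level with $2n(l_i-1)\le e_i$. The monomials of
degree $t$ in a cell of level $l_i$ have a common divisor $u_i$ of
degree $t-e_i$. The monomials of $R_t$ lie in one cell whose level is
comparable to $t+1$. Place disjoint cells of levels $l_i$ in it, largest
first. This is possible until it is covered, and the hypothesis provides
enough volume.
\end{proof}

Before the proof of the main theorem we explain what is left to do.
Proposition \ref{window} allows a failure only where the Euler
characteristic of the Koszul complex is very small. Requiring the forms
to vanish on $Z$ moves this Euler characteristic down by $|Z|$ for
$\Kos^{(1)}$, and up by a multiple of $|Z|$ for $\Kos^{(2)}$. So the
proposition decides both complexes. We then release the base points to
first order, somewhat as in the differential Horace method, and find the
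rank of the resulting map by symmetry. Concavity of ranks is used in a
related way in \cite{Ne,BC}.

\begin{theorem}\label{maintheorem}
For each $n$ there is an integer $j_0(n)$ with the following property.
Let $f_1,\ldots,f_r$ be any number of generic forms in $n$ variables
over a field of characteristic zero, of degrees $d_1\le\cdots\le d_r$.
Then for all $j\ge j_0(n)$ the map
\[
 f_r:\bigl(S/(f_1,\ldots,f_{r-1})\bigr)_{j-d_r}\longrightarrow
 \bigl(S/(f_1,\ldots,f_{r-1})\bigr)_j
\]
is injective or surjective.
\end{theorem}

\begin{proof}
Suppose there is a counterexample for each of infinitely many $j$. Then
$r>n$, and $d_n\ge j/n$ because the cokernel is nonzero. So $q<n$ of the
degrees are $o(j)$. Let $R$ be the quotient by these forms, let $m=n-q$,
and renumber the others as $f_1,\ldots,f_r$. Now $r>m$, but $r$ may be
unbounded. Put $e_i=j-d_i\ge0$.

\emph{Case 1: $e_r/j$ has a positive limit.} Then $m\ge2$, since for
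$m=1$ the cokernel vanishes beyond degree $d_1+o(j)$. By lemma
\ref{covering} with $t=j$, the number $r$ is bounded. So we have a plain
system with $\delta_r<1$, and both $H_0(\Kos)_j$ and $H_1(\Kos)_j$ are
nonzero. Proposition \ref{vanishing} gives $z_m=1$.

Let $E(y)$ be the Euler characteristic of $\Kos$ in degree $y$, and let
$w=\lfloor j^{1/4}\rfloor$. Proposition \ref{window} gives
$E(j+w)\le0\le E(j-w)$. Consecutive values of $E$ differ by
$O(\omega/j)$. Hence $E(y)=o(k)$ for $|y-j|\le w$, where
$k=Ds^{m-1}$.

Pass to the pointed system with the same degrees, for which $|Z|=k$. In
the degrees concerned, $R/I_Z$ has dimension $k$ and $R/I_Z^2$ has
dimension $mk$. So the Euler characteristics of $\Kos^{(1)}$ and
$\Kos^{(2)}$ are
\[
 E(y)-k<0\qquad\mbox{and}\qquad E(y)+(r-m)k>0.
\]
Thus $H_1(\Kos^{(1)})_{j-w}$ and $H_0(\Kos^{(2)})_{j+w}$ are nonzero. By
proposition \ref{window},
\[
 H_0(\Kos^{(1)})_j=0,\qquad H_1(\Kos^{(2)})_j=0.
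\]
The first equality says that $H_0(\Kos)_j=K^Z$. So $H=H_1(\Kos)_j$ has
dimension $k-E(j)$. The second says that $H$ embeds in
$\bigoplus_{p\in Z}K^r$ by evaluating the coefficients of a syzygy.
Dually, $H^*$ is the sum of subspaces $V_p$, the images of the $k$
summands.

Deform $f_i$ to $f_i+\epsilon g_i$ with $g_i$ generic. The rank of
$\bigoplus R_{e_i}\to R_j$ rises by at least the rank of the induced map
from its kernel to its cokernel, that is, of
\[
 H\to K^Z,\qquad
 (a_i)\mapsto\Bigl(\sum_ia_i(p)g_i(p)\Bigr)_{p\in Z}.
\]
The values $g_i(p)$ are independent. So the rows of this map are generic
vectors, one from each $V_p$. By Rado's theorem \cite{Ra} they span a
space of dimension
\[
 \min_{Y\subset Z}\Bigl(\dim\sum_{p\in Y}V_p+k-|Y|\Bigr).
\]
The Galois group of $Z$ over the field generated by all the coefficients
is the full symmetric group, as it is for the generic hypersurface
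section of any integral curve in characteristic zero \cite{Ha}. Hence
$\dim\sum_{p\in Y}V_p$ depends only on $|Y|$. Being submodular, it is a
concave function of $|Y|$. The minimum is therefore attained at
$Y=\emptyset$ or $Y=Z$, and equals $\min\{k,k-E(j)\}$.

It follows that for generic forms $\dim H_0(\Kos)_j\le\max\{E(j),0\}$.
Since the homology beyond $H_1$ vanishes, one of $H_0(\Kos)_j$ and
$H_1(\Kos)_j$ is zero. This is a contradiction.

\emph{Case 2: $e_r=o(j)$.} The kernel contains some $a\ne0$ in
$R_{e_r}$. By lemma \ref{derivative} with $k=0$ we have
$aR_{d_r}\subset I$, so
\begin{equation}\label{survive}
 (R/I)_j=(R/(a,I))_j\ne0.
\end{equation}
If $m=1$, choose $a$ over the field generated by the coefficients of the
forms. Over that field $R$ is a domain of dimension one. So $R/(a)$
vanishes beyond degree $o(j)$, which is absurd. Let $m\ge2$. Then
$R/(a)$ is negligible, and proposition \ref{large}(a) gives:
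\begin{itemize}
\item[($*$)] If $\mathbf g$ is a plain system over $R$ with at least $m$
large forms, all $\delta_i<1$, and $z_{m-1}<1$, then
$(R/(b,\mathbf g))_j=0$ for every nonzero $b\in R$ of degree $o(j)$.
\end{itemize}

Fix $r_0$, and consider the system of those $f_i$ with $i\le r_0$ and
$\lim d_i/j<1$. By (\ref{survive}) and ($*$), it has fewer than $m$
forms or it has $z_{m-1}\ge1$. Either way its function $F_m$ is
nondecreasing on $[0,1]$. So $F_m(1)\ge\delta_1^{m-1}/(m-1)!$, where
$\delta_1=\lim d_1/j>0$. But $(R/I)_j$ is negligible, and so is
$R_{e_i}$ if $d_i\sim1$. By theorem \ref{asymptotic} there is thus a
constant $c_1>0$ such that
\begin{equation}\label{tail}
 \sum_{i>r_0}\dim R_{e_i}\ge c_1\omega\qquad\mbox{for every }r_0.
\end{equation}
In particular $r$ is unbounded. On the other hand lemma \ref{covering}
gives $\sum_i\dim R_{e_i}<C\dim R_j$, so $\lim e_i/j$ tends to zero as
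$i\to\infty$.

Choose a small $\tau>0$, put $t=\lfloor\tau j\rfloor$, and take $r_0$
with $e_i\le t$ for $i>r_0$. By (\ref{tail}) we can select among these
indices $N$ disjoint sets, each satisfying the hypothesis of lemma
\ref{covering}. Here $N\ge c_2\tau^{1-m}$ is fixed, and $c_2>0$ does not
depend on $\tau$. The existence of $a\ne0$ in $R_{e_r}$ with
$(R/(a,I))_j\ne0$ is a closed condition on the $f_i$. So it persists
when we specialize the forms in the $l$th set to $G_lu_i$, with $G_l$
generic of degree $j-t$ and the $u_i$ as in the lemma. We find
$(R/(a,G_1,\ldots,G_N))_j\ne0$ for some such $a$.

For the system of the $G_l$, and $\tau$ small, we have $N\ge m$ and
\[
 \chi_{m-1}(1)=\frac{1-N\tau^{m-2}}{(m-2)!}<0.
\]
Thus $z_{m-1}<1$, contrary to ($*$).
\end{proof}

Call $d_1\le\cdots\le d_r$ \emph{irredundant} if generic forms of these
degrees generate their ideal minimally. We may assume that $j_0(n)$ is
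nondecreasing in $n$.

\begin{corollary}
In characteristic zero, Fr\"oberg's conjecture in $n$ variables holds
whenever at most $n+1$ of the degrees are less than $j_0(n)$. It fails
for at most finitely many irredundant sequences of degrees.
\end{corollary}

\begin{proof}
If a form of degree $d$ acts with maximal rank in every degree on an
algebra with Hilbert series $H$, the quotient has series $[(1-T^d)H]$.
Adjoin the forms in order of increasing degree. By the theorem, the
conjecture holds for a sequence as soon as it holds for the subsequence
of degrees less than $j_0(n)$. The first assertion follows from the case
$r\le n+1$ \cite{St}. A sequence which fails thus contains $n$ degrees
less than $j_0(n)$, and the quotient by these forms vanishes in degree
$nj_0(n)$. If the sequence is irredundant, this bounds both its degrees
and its length.
\end{proof}

We return to Galligo's ideal. Let $H_k(y)$ be the coefficient of $T^y$
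in (\ref{froberg}) with $k$ in place of $n$. The deduction below is
standard; compare \cite{HW}.

\begin{corollary}
Suppose all $d_i\ge j_0(n)$, and let $J$ be the reverse lexicographic
generic initial ideal of the generic forms. The number of minimal
generators of $J$ of degree $y\ge1$ whose last variable is $x_k$ is
\[
 H_{k-1}(y)+H_k(y-1)-H_k(y).
\]
These numbers determine the graded Betti numbers of $J$.
\end{corollary}

\begin{proof}
In this order, taking initial ideals commutes with setting the last
variables equal to zero. So $S/(J,x_{k+1},\ldots,x_n)$ has Hilbert
function $H_k$. Since $J$ is Borel-fixed, the kernel of $x_k$ on this
ring has as a basis the monomials $u$ for which $x_ku$ is a minimal
generator of $J$ with last variable $x_k$. The cokernel has Hilbert
function $H_{k-1}$. This gives the count, and the Betti numbers follow
from \cite{EK}.
\end{proof}

We end with two remarks on what has not been proved. First, the argument
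is by contradiction and gives no value for $j_0(n)$. The conjecture is
not settled here for the finitely many remaining sequences in each
number of variables. Characteristic zero is used in lemma
\ref{derivative}, in case 1 of proposition \ref{line}, in lemma
\ref{lowprimes}, and for the Galois group of $Z$. Second, the last
corollary counts the generators of the Borel-fixed ideal but does not
name them. To obtain the conjecture of Moreno-Soc\'ias in the same range
one would need theorem \ref{maintheorem} with a power of a generic
linear form, of any degree, in place of $f_r$.

\end{document}
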